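# Attainment of the information bound in semi-parametric mixture and multisample models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stein's principle says that a semi-parametric problem is as hard as its hardest parametric submodel. It is false in general, and for latent variable models it has been verified only under special structure. We prove it for every compact identifiable model that is continuously differentiable in the parameter of interest and convex in the nuisance parameter: $n$ times the minimax quadratic risk converges to the supremum of the trace of the inverse efficient information. No condition is placed on the efficient score, on the information operator or on the rate at which the nuisance parameter can be estimated. We also find the exact local minimax risk, and show that it is finite if and only if an unbiased estimating function with non-singular derivative exists. The results cover the incidental parameters of Neyman and Scott, and the Scott–Wild reparametrization carries them to multisample models.

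## 1. Introduction

Scott and Wild [24, 25] showed that, under many response-selective designs, the profile likelihood can be computed from a model with finitely many additional parameters. Efficiency was established for particular designs by Breslow, Robins and Wellner [9], Breslow, McNeney and Wellner [8] and Lee and Hirose [18]. Hirose and Lee [13] then gave general conditions under which a finite-dimensional reparametrization of the least favorable submodel reproduces the efficient score. Their result starts from an explicit least favorable submodel. When a covariate is latent or mismeasured, such a submodel is rarely available, and it is not clear that any estimator attains the information bound.

This question goes back to Stein [26]; see van der Vaart and Wellner [32] for its history. Ritov and Bickel [22] showed that the information can be positive while no estimator converges at any polynomial rate, so some structure is needed. Bickel [4] had observed that convexity in the nuisance parameter helps, because it tends to keep the efficient score unbiased at wrong values of that parameter. However, the constructions of Bickel [4], Schick [23] and Klaassen [17] take as given a root-$n$ consistent estimator and a suitable estimator of the efficient score.

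For mixture models these ingredients have been supplied when the latent variable has a sufficient statistic (van der Vaart [29, 30], Pfanzagl [20]), when it is observed in part of the sample (Bickel and Ritov [6]), or under regularity conditions on the efficient score (Bhanja and Ghosh [3]). The methods of Tsiatis and Ma [28], Bonhomme [7] and Argañaraz and Escanciano [2] work with a sufficiently regular family of unbiased estimating functions. The general obstacle is that the efficient score involves a projection onto the closure of the range of an ill-posed operator. It need not be continuous in the parameter, and the nuisance parameter may be estimable only at a logarithmic rate.

Our purpose is to show that none of this additional structure is needed.

Let $\mathcal P=\{P_{\theta,\eta}:\theta\in\Theta,\eta\in H\}$ have densities $p_{\theta,\eta}$ with respect to a $\sigma$-finite measure $\mu$ on a countably generated space $\mathcal X$. The set $\Theta\subset R^d$ is compact and convex with non-empty interior, and $H$ is a compact metric space. The parameter of interest $\beta=A\theta$ consists of the first $m$ coordinates of $\theta$. The case $\beta=\theta$ is the main one; the extra coordinates are used for multisample models. Write $\xi_{\theta,\eta}=p_{\theta,\eta}^{1/2}$. We assume:

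* **(C1)** The map $\theta\mapsto\xi_{\theta,\eta}$ is differentiable in $L_2(\mu)$, with derivative $\dot\xi=\frac12\dot\ell\,\xi$. Both $\xi$ and $\dot\xi$ are jointly continuous in $(\theta,\eta)$ as maps into $L_2(\mu)$.
* **(C2)** The distribution $P_{\theta,\eta}$ determines $\theta$ and $\dot\xi_{\theta,\eta}$. This holds if $(\theta,\eta)$ is identifiable.
* **(C3)** For each $\theta$, the set $\mathcal P_\theta=\{P_{\theta,\eta}:\eta\in H\}$ is convex.

Let $I^*(P)$ be the efficient information for $\theta$, and let $\mathcal P^{\rm int}$ be the part of $\mathcal P$ where $\theta$ is interior to $\Theta$. Under these three conditions we prove that
$$
\lim_{n\to\infty}\ n\,\inf_{\tilde\theta_n}\ \sup_{P\in\mathcal P}E_P|\tilde\theta_n-\theta|^2=\sup_{P\in\mathcal P^{\rm int}}\operatorname{tr}I^*(P)^{-1},\tag{1.1}
$$
whether the right side is finite or not. We also construct one estimator that is locally asymptotically minimax wherever the local minimax risk for $\theta$ is finite. It is efficient in the classical sense wherever the bound is upper semicontinuous in the nuisance parameter.

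The proof uses the duality between hardest subproblems and linear estimators. This idea is due, for affine functionals on convex models, to Donoho and Liu [10], Juditsky and Nemirovski [16] and Polyanskiy and Wu [21], who determine the risk up to constant factors. Hirshberg and Wager [14] use minimax linear weights to obtain efficiency for linear functionals of a regression. In our problem the model is not convex and $\theta$ is not an affine functional. We therefore apply duality at one value of $\theta$ at a time, and then shrink the range of $\theta$ until the loss caused by curvature vanishes.

Section 1.1 lists examples. Section 2 relates least favorable submodels to estimating functions, and Section 3 contains the main result. Section 4 treats multisample models, including a case-control study with a mismeasured exposure. Technical proofs are in the Appendices.

### 1.1. Examples

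**Example 1 (Mixture model).** Here $p_{\theta,G}(x)=\int k(x|z;\theta)\,dG(z)$, with a known kernel and an unknown distribution $G$. Random effects, frailty and measurement error models are of this form.

**Example 2 (Incidental parameters).** The observations are independent with densities $k(\cdot|z_i;\theta)$, where $z_1,\dots,z_n$ are unknown constants. Neyman and Scott [19] showed that maximum likelihood can be inconsistent or inefficient here. Bickel and Klaassen [5] and Strasser [27] related the information bound to that of Example 1.

**Example 3 (Response-selective sampling).** There are $S$ independent samples, with densities
$$
p_s(x;\beta,\eta)=\frac{k_s(x;\beta,\eta)}{W_s(\beta,\eta)},\qquad W_s=\int k_s\,d\mu,\tag{1.2}
$$
where each $k_s$ is affine in $\eta$. The biased sampling models of Gilbert [11] have this form, as do the case-control, missing data and two-phase designs in [13]. The form is preserved when covariates are hidden or contaminated.

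**Example 4 (Case-control study with a mismeasured exposure).** Disease status follows a logistic regression on an exposure $Z\in[0,1]$ with slope $\beta$. For controls $(s=0)$ and cases $(s=1)$ we observe only $X=Z+\varepsilon$. The error is independent of exposure and status, and has a known density $e$. There is no validation sample. If $g$ is the density of $Z$ among controls, then (1.2) holds with
$$
k_s(x;\beta,g)=\int_0^1e(x-z)\exp(s\beta z)g(z)\,dz .
$$

## 2. Least favorable submodels and estimating functions

We write $Pf=\int f\,dP$, $\|P-Q\|=\int|p-q|\,d\mu$ and $\dot p=\dot\ell_Pp$. The symbol $|\cdot|$ denotes the Euclidean or Frobenius norm, and $\operatorname{Var}$ the trace of a covariance matrix. For $r\ge0$, put $\|u\|_r^2=\int|u|^2/r\,d\mu$, with $0/0=0$.

By (C1), $\mathcal P$ is compact, and for some constant $C_0>0$,
$$
\|P_{\theta,\eta}-P_{\theta',\eta}\|\le C_0|\theta-\theta'|.\tag{2.1}
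$$
By (C2) and compactness, $\theta(P)$ and $\dot\xi_P$ are uniformly continuous functions of $P$.

For $P\in\mathcal P_\theta$, the nuisance tangent space $\mathcal T(P)$ is the closed linear span of the scores of all one-sided paths in $\mathcal P_\theta$ that start at $P$ and are differentiable in quadratic mean. The efficient score is $\ell^*=\dot\ell-\Pi(\dot\ell\,|\,\mathcal T(P))$, and $I^*(P)=P\ell^*\ell^{*T}$. The information bounds for $\beta$ and $\theta$ are
$$
v(P)=\operatorname{tr}AI^*(P)^{-1}A^T,\qquad V(P)=\operatorname{tr}I^*(P)^{-1}.
$$
Both are set to $\infty$ if $I^*(P)$ is singular.

We also use the smaller space $\mathcal T^\circ(P)$, the closed span of the functions $b/p$ for which both $p+b$ and $p-b$ are densities in $\mathcal P_\theta$. It defines $I^\circ\ge I^*$, $v^\circ\le v$ and $V^\circ\le V$ in the same way. Let
$$
U(Q,\delta)=\{P\in\mathcal P_{\theta(Q)}:\|P-Q\|<\delta\},\qquad \bar v(P_0)=\lim_{\delta\downarrow0}\ \sup_{U(P_0,\delta)}v,
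$$
and define $\bar V$, $\bar v^\circ$ and $\bar V^\circ$ likewise. These upper limits are taken with $\theta$ held fixed.

Following Godambe [12] and Amari and Kawanabe [1], we call $f$ an *estimating function at* $\theta$ if
$$
Pf=0\ \text{ for all }P\in\mathcal P_\theta,\qquad\sup_{P\in\mathcal P_\theta}P|f|^2<\infty .
$$
No relation between estimating functions at different values of $\theta$ is required.

The first lemma turns a bound on the difficulty of all nearby parametric submodels into one estimating function that works for all of them.

**Lemma 2.1 (Duality).** *For every $K\ge1$ and $\epsilon\in(0,1)$ there is $\delta_0\in(0,1)$ with the following property. Let $Q\in\mathcal P$, $\delta\le\delta_0$ and $U=U(Q,\delta)$. Suppose that $V^\circ\le K$ and $v^\circ\le a$ on $U$. Then there is an $R^m$-valued estimating function $f$ at $\theta(Q)$ such that $Qf\dot\ell_Q^T=A$ and*
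$$
P|f|^2\le a+\epsilon,\qquad|Pf\dot\ell_P^T-A|\le\epsilon\qquad(P\in U).
$$

**Proof.** We may assume $a\le K$. By Lemma A.1, given any small $\kappa>0$, we can choose $\delta_0$ so that $\|\dot p-\dot q\|_{p+q}\le\kappa$ for all $P\in U$. Put $\vartheta=\theta(Q)$ and
$$
\mathcal D=\{c(p_1-p_2):c\ge0,\ P_1,P_2\in\mathcal P_\vartheta\}.
$$
By (C3), $\mathcal D$ is a linear space.

*Step 1: an inequality.* Fix $P\in U$, an $m\times d$ matrix $T$ and $b\in\mathcal D^m$. Put $u=T\dot q+b$. Write $b_i=c_i(p_{i1}-p_{i2})$, let $\tilde p$ be the average of these $2m$ densities, and set
$$
p'=(1-\kappa-\gamma)p+\kappa q+\gamma\tilde p .
$$
For a small enough $\gamma\in(0,\kappa]$, we have $P'\in U$. A small multiple of $b_i$ can be added to or subtracted from $p'$ without leaving $\mathcal P_\vartheta$, so $b_i/p'\in\mathcal T^\circ(P')$. Therefore $x=\|T\dot p'+b\|_{p'}$ is finite and $x\ge|TI^\circ(P')^{1/2}|$. The hypotheses and the Cauchy–Schwarz inequality give
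$$
|T|\le K^{1/2}x,\qquad|\operatorname{tr}AT^T|\le a^{1/2}x .
$$
Since $p'\ge\kappa(p'+q)/2$, we have $\|\dot p'-\dot q\|_{p'}\le(2\kappa)^{1/2}$. Since also $p'\ge(1-2\kappa)p$,
$$
x\le\|u\|_{p'}+(2\kappa)^{1/2}|T|\le(1-2\kappa)^{-1/2}\|u\|_p+(2K\kappa)^{1/2}x .
$$
It follows that
$$
|\operatorname{tr}AT^T|\le c\,a^{1/2}\|T\dot q+b\|_p,\qquad c=(1-2\kappa)^{-1/2}\{1-(2K\kappa)^{1/2}\}^{-1}.\tag{2.2}
$$

*Step 2: extension.* Define $N(u)=\inf_{P\in U}\|u\|_p$ for $u\in L_1(\mu)^m$. Suppose $a_i>\|u_i\|_{p_i}$ for $i=1,2$, and let $\lambda=a_1/(a_1+a_2)$. Then
$$
\|u_1+u_2\|^2_{\lambda p_1+(1-\lambda)p_2}\le\frac{a_1^2}{\lambda}+\frac{a_2^2}{1-\lambda}=(a_1+a_2)^2 .
$$
As $U$ is convex, $N$ is a seminorm on the linear space $\mathcal E=\{u:N(u)<\infty\}$. This space contains every $T\dot q+b$, by Step 1. By (2.2), the formula $\phi(T\dot q+b)=\operatorname{tr}AT^T$ defines a linear functional with $|\phi|\le ca^{1/2}N$. Extend it to $\mathcal E$, with the same bound, by the Hahn–Banach theorem.

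*Step 3: representation.* For each $P\in U$, the Riesz theorem gives $f_P$ such that $P|f_P|^2\le c^2a$ and $\phi(hp)=Pf_P^Th$ for all $h\in L_2(P)^m$. Let $P_*=\sum_j2^{-j}P_j$, where $(P_j)$ is dense in $U$. Then $P_*\in U$, and $P_*$ dominates $U$. Put $f=f_{P_*}$.

Evaluating $\phi$ at functions $u$ with $|u|\le\min(p,p_*)$ shows that $f_P=f$, $P$-almost surely. Hence $\phi(u)=\int f^Tu\,d\mu$ on $\mathcal E$, and $P|f|^2\le c^2a$ on $U$. For every $P\in\mathcal P_\vartheta$, the mixture $(1-\delta/3)Q+(\delta/3)P$ lies in $U$, so $P|f|^2$ is bounded on $\mathcal P_\vartheta$.

Because $\phi$ vanishes on $\mathcal D^m$, the mean $Pf$ is constant on $\mathcal P_\vartheta$. Subtract this constant from $f$. The definition of $\phi$ gives $Qf\dot\ell_Q^T=A$. Finally, for $P\in U$,
$$
|Pf\dot\ell_P^T-A|\le(P|f|^2+Q|f|^2)^{1/2}\|\dot p-\dot q\|_{p+q}\le c(2K)^{1/2}\kappa .
$$
Take $\kappa$ small enough. ∎

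**Theorem 2.1 (The bound in terms of estimating functions).** *Let $P_0\in\mathcal P_{\theta_0}$. Then $\bar V(P_0)=\bar V^\circ(P_0)$. This number is finite if and only if there is an $R^d$-valued estimating function $f$ at $\theta_0$ with $P_0f\dot\ell^T$ non-singular. In that case,*
$$
\bar v(P_0)=\bar v^\circ(P_0)=\inf_f\ \lim_{\delta\downarrow0}\ \sup_{P\in U(P_0,\delta)}P|f|^2,\tag{2.3}
$$
*where the infimum is over estimating functions at $\theta_0$ with $P_0f\dot\ell^T=A$.*

**Proof.** Let $f$ be an estimating function at $\theta_0$. By Lemma A.2, it is orthogonal to $\mathcal T(P)$ for every $P\in\mathcal P_{\theta_0}$. Thus $D(P)=Pf\dot\ell_P^T$ equals $Pf\ell_P^{*T}$. The map $D$ is continuous on $\mathcal P_{\theta_0}$, by Lemma A.1 and the Cauchy–Schwarz inequality. If $D(P)$ is square and non-singular, then $I^*(P)$ is non-singular. Whenever $I^*(P)$ is non-singular, projecting $f$ on the span of $\ell_P^*$ gives
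$$
P|f|^2\ge|D(P)I^*(P)^{-1/2}|^2 .
$$
So a non-singular $D(P_0)$ implies $\bar V(P_0)<\infty$. When $\bar V(P_0)<\infty$, the same inequality shows that $\bar v(P_0)$ is at most the infimum in (2.3).

Conversely, suppose $\bar V^\circ(P_0)<\infty$. Lemma 2.1, applied with $\beta=\theta$, gives an estimating function for which $D(P_0)$ is the identity. Applied to $\beta$, it shows that the infimum is at most $\bar v^\circ(P_0)\le\bar v(P_0)$. This proves (2.3), and the case $\beta=\theta$ gives $\bar V=\bar V^\circ$. ∎

**Corollary 2.1 (Semicontinuity).** *Suppose that $I^*(P_0)$ is non-singular and that either*

1. *$p\le Cp_0$ for all $P\in\mathcal P_{\theta_0}$ and some constant $C$; or*
2. *$\ell^*$ is a limit in $L_2(P_0)$ of bounded estimating functions.*

*Then $\bar V(P_0)<\infty$ and $\bar v(P_0)=v(P_0)$. In case 1, $\mathcal T(P_0)$ is the closed span of the functions $(p-p_0)/p_0$, $P\in\mathcal P_{\theta_0}$.*

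**Proof.** In case 1, $(p-p_0)/p_0$ is the score of the path $(1-t)P_0+tP$. Any mean-zero element of $L_2(P_0)$ orthogonal to these scores is an estimating function, and so is orthogonal to $\mathcal T(P_0)$. This identifies $\mathcal T(P_0)$ and shows that $\ell^*$ is an estimating function. For $f=AI^{*-1}\ell^*$, dominated convergence gives $P|f|^2\to v(P_0)$ as $P\to P_0$. Now apply Theorem 2.1. In case 2, use $f=A(P_0h\dot\ell^T)^{-1}h$, where $h$ is a bounded estimating function close to $\ell^*$. ∎

The function in Lemma 2.1 is tied to one value of $\theta$, and it may not be integrable at nearby values. Truncation repairs this. The proof is in Appendix B.

**Lemma 2.2 (Nearly unbiased bounded functions).** *For every $K\ge1$ and $\epsilon\in(0,1)$ there is $\delta_1>0$, and for every $\delta\le\delta_1$ there is $r_*\in(0,1]$, with the following property. Suppose $V^\circ\le K$ and $v^\circ\le a$ on $U(Q,\delta)$, and let $0<r\le r_*$. Then there is a function $g$ with $|g-A\theta(Q)|\le3(K+1)/(\epsilon r)$ such that*
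$$
|Pg-A\theta(P)|\le\epsilon r,\qquad\operatorname{Var}_Pg\le a+\epsilon
$$
*for all $P\in\mathcal P$ with $\|P-Q\|\le\delta/2$ and $|\theta(P)-\theta(Q)|\le r$.*

The lemma also applies with $\beta=\theta$ and $a=K$. We take $\delta_1$ and $r_*$ to serve for both cases.

### 2.1. Example: Mixture model (continued)

Condition (C3) is immediate for mixtures, and (C1) follows from a condition on the kernel alone. In the next lemma, proved in Appendix B, the kernel $k\ge0$ need not integrate to one. For a probability measure $\nu$ on a countably generated space $\mathcal Z$, let $H_c$ be the set of $\nu$-densities $g$ with $1/c\le g\le c$.

**Lemma 2.3 (Regularity of mixtures).** *Condition (C1) holds in each of the following cases.*

1. *$\mathcal Z$ is a compact metric space, $k^{1/2}(\cdot|z;\theta)$ satisfies (C1) with $z$ in place of $\eta$, and $H$ is the set of all distributions on $\mathcal Z$, with the weak topology.*
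2. *$k^{1/2}(\cdot|\cdot;\theta)$ satisfies (C1) in $L_2(\mu\times\nu)$, and $H=H_c$, with the weak-star topology.*
3. *$k$ is as in case 2, $H$ is an $L_1(\nu)$-compact convex subset of $H_c$, and the observation is obtained from a pair with density $k(y|z;\theta)g(z)$ by a known random selection or coarsening.*

Case 2 requires no smoothness of $g$, and no continuity of the kernel in $z$.

## 3. Main result

Estimators may be randomized. For $P_0\in\mathcal P^{\rm int}$ with $\theta(P_0)=\theta_0$, define the local risk
$$
R(\tilde\beta,P_0)=\lim_{\delta\downarrow0}\ \lim_{B\to\infty}\ \limsup_{n\to\infty}\ \sup_{\substack{\|P-P_0\|<\delta\\|\theta(P)-\theta_0|\le Bn^{-1/2}}}nE_P|\tilde\beta_n-A\theta(P)|^2 .
$$
Fix any sequence $\alpha_n\to0$ with $\alpha_n\ge n^{-1/2}$. The estimator $\hat\beta_n$ in the following theorems is constructed in Section 3.1. It depends only on the model and on this sequence.

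**Theorem 3.1 (Exact minimax risk).** *Assume (C1)–(C3). If $\beta\ne\theta$, assume also that $V$ is bounded on $\mathcal P^{\rm int}$. Then*
$$
\lim_{n\to\infty}\ n\,\inf_{\tilde\beta_n}\ \sup_{P\in\mathcal P}E_P|\tilde\beta_n-\beta|^2=\sup_{P\in\mathcal P^{\rm int}}v(P),
$$
*and $\hat\beta_n$ attains this limit. The same is true if the supremum on the left is taken over all independent observations whose laws $P_1,\dots,P_n$ belong to a common $\mathcal P_\theta$.*

**Theorem 3.2 (Local optimality and efficiency).** *Assume (C1)–(C3), and let $P_0\in\mathcal P^{\rm int}$.*

*(a) If $\bar V(P_0)=\infty$, every estimator of $\theta$ has infinite local risk at $P_0$.*

*(b) If $\bar V(P_0)<\infty$, then $R(\hat\beta,P_0)=\bar v(P_0)\le R(\tilde\beta,P_0)$ for every estimator $\tilde\beta_n$.*

*(c) Suppose that $\bar V(P_0)<\infty$ and $\bar v(P_0)=v(P_0)$, as in Corollary 2.1. Put $\psi=AI^{*-1}\ell^*$. Under $P_0$,*
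$$
n^{1/2}(\hat\beta_n-\beta_0)=n^{-1/2}\sum_{i=1}^n\psi(X_i)+o_P(1).
$$
*Moreover, $n^{1/2}(\hat\beta_n-A\theta_n)$ converges in law to $N(0,AI^{*-1}A^T)$ whenever the $X_i$ are independent with laws $P_{ni}\in\mathcal P_{\theta_n}$ satisfying*
$$
\theta_n=\theta_0+O(n^{-1/2}),\qquad\Bigl\|n^{-1}\sum_iP_{ni}-P_0\Bigr\|=O(\alpha_n).
$$

Together with Theorem 2.1, parts (a) and (b) show that $\theta$ can be estimated with finite local risk exactly when an estimating function with non-singular derivative exists at $\theta_0$.

**Remark 3.1.** The upper limit in (b) cannot be replaced by $v(P_0)$. Adjoin a point $*$ to the real line. For $|\theta|\le1$, $\eta_i\ge0$ and $\eta_1+\eta_2\le1/2$, let
$$
P_{\theta,\eta}=(1-\eta_1-\eta_2)N(\theta,1)+\tfrac{\eta_1}2\{N(-2,1)+\delta_*\}+\tfrac{\eta_2}2\{N(2,1)+\delta_*\}.
$$
At $\theta=0$ and $\eta=0$, a differentiable path gives mass $o(t^2)$ to $*$. Its nuisance score is therefore zero, and $v=1$. At nearby points with $\eta_1,\eta_2>0$, the difference of the $N(2,1)$ and $N(-2,1)$ densities is a nuisance direction. Projecting on it gives $\bar v\ge(1-4/\sinh4)^{-1}>1$.

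### 3.1. The estimator

The estimator repeatedly halves a range for $\theta$, each time applying a minimax linear estimator to a fresh block of data.

Fix an integer $L\ge4$. Apply Lemma 2.2 with $K=L$ and $\epsilon=1/(8L^5)$, and take $\delta=\delta(L)=\min(\delta_1,1/L)$. Put $r_j=2^{-j}r_*/4$. For large $n$, let $J$ be the largest integer with $r_J\ge L^4n^{-1/2}$.

Split the sample uniformly at random into blocks $B_{-1},B_0,\dots,B_J$ of sizes
$$
N_{-1}=\lceil n/L\rceil,\qquad N_j=\lceil2^{j-J}n/L\rceil\quad(0\le j<J),
$$
with $B_J$ containing the rest. For large $n$, we have $N_J\ge(1-3/L)n$, and every block has at least $n^{1/2}$ elements.

*Initial step.* By compactness, there are finitely many sets $F_l$ and a number $c_1>0$ such that, for $P,P'\in\mathcal P$,
$$
\max_l|P(F_l)-P'(F_l)|\le c_1\ \Longrightarrow\ \|P-P'\|\le\delta/8,\quad|\theta(P)-\theta(P')|\le r_0 .\tag{3.1}
$$
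From a finite $c_1/4$-net of $\mathcal P$, choose $\hat Q$ to minimize the largest difference between $\hat Q(F_l)$ and the frequency of $F_l$ in $B_{-1}$. Put $t_0=\theta(\hat Q)$.

*Step $j$, for $0\le j\le J$.* Let $A_j$ be the identity matrix for $j<J$, and let $A_J=A$. Define
$$
\mathcal W_j=\{P\in\mathcal P:\|P-\hat Q\|\le\delta/4,\ |\theta(P)-t_j|\le2r_j\}.
$$
Let $g_j$ solve, to within $1/L$, the convex problem
$$
\text{minimize }\sup_{P\in\mathcal W_j}\operatorname{Var}_Pg\quad\text{subject to}\quad\sup_{P\in\mathcal W_j}|Pg-A_j\theta(P)|\le\frac{r_j}{2L^5},\quad\sup_x|g(x)-A_jt_j|\le\frac{10L^6}{r_j}.\tag{3.2}
$$
If $\mathcal W_j$ is empty or the problem is infeasible, put $g_j=A_jt_j$. Let $y_j$ be the average of $g_j$ over $B_j$.

For $j<J$, round $y_j$ to a fixed lattice with error at most $r_j/8$. Take the result as $t_{j+1}$ if it lies within $2r_j$ of $t_j$, and otherwise put $t_{j+1}=t_j$. Finally, let $\hat\beta_{n,L}$ be the projection of $y_J$ on the ball with center $At_J$ and radius $2r_J$. Only finitely many problems (3.2) can arise, so the estimator is measurable.

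**Lemma 3.1 (Risk bound).** *There are numbers $n_L$, and $\zeta_L\to0$, such that the following holds for $n\ge n_L$. Let the $X_i$ be independent with laws $P_i\in\mathcal P_\theta$, and put $\bar P=n^{-1}\sum P_i$. Suppose that, for some $\vartheta\in\Theta$ with $|\vartheta-\theta|\le Ln^{-1/2}$,*
$$
V\le L\quad\text{and}\quad v\le a\qquad\text{on }\{P\in\mathcal P_\vartheta:\|P-\bar P\|<2/L\}.
$$
*Then*
$$
nE|\hat\beta_{n,L}-\beta|^2\le\frac{a+2/L}{1-3/L}+\zeta_L .
$$

**Proof.** By (C3), $\bar P=P_{\theta,\eta}$ for some $\eta$. Put $Q=P_{\vartheta,\eta}$. By (2.1), $\|Q-\bar P\|\le\delta/8$ for large $n$. The hypotheses of Lemma 2.2 therefore hold on $U(Q,\delta)$.

Let $\bar P_j\in\mathcal P_\theta$ be the average of the laws in block $B_j$. Let $E_0$ be the event that
$$
\|\hat Q-\bar P\|\le\delta/8,\qquad|t_0-\theta|\le r_0,\qquad\max_j\|\bar P_j-\bar P\|\le\delta/8 .
$$
We use (3.1) and the inequalities of Hoeffding [15] for independent variables and for sampling without replacement. They give $\Pr(E_0^c)\le C_L(\log n)\exp(-c_Ln^{1/2})$, with constants depending only on $L$ and the model. The estimator is bounded, so $E_0^c$ contributes at most $1/L$ to the normalized risk for large $n$.

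Define $E_{j+1}=E_j\cap\{|t_{j+1}-\theta|\le r_{j+1}\}$. Condition on the split and on the blocks before $B_j$, and suppose that $E_j$ occurs. Then $\bar P_j\in\mathcal W_j$, and every $P\in\mathcal W_j$ satisfies
$$
\|P-Q\|\le\delta/2,\qquad|\theta(P)-\vartheta|\le4r_j .
$$
Lemma 2.2 with $r=4r_j$ provides a function that is feasible in (3.2). Hence
$$
\sup_{\mathcal W_j}\operatorname{Var}_Pg_j\le L+1\quad(j<J),\qquad\sup_{\mathcal W_J}\operatorname{Var}_Pg_J\le a+2/L .\tag{3.3}
$$
The conditional mean of $y_j$ is $\bar P_jg_j$. Its conditional variance is at most $N_j^{-1}\operatorname{Var}_{\bar P_j}g_j$.

Let $j<J$. Since $N_jr_j^2\ge L^72^{J-j}$, Bernstein's inequality gives
$$
\Pr(|y_j-\bar P_jg_j|>r_j/4)\le2d\exp(-cN_jr_j^2/L^6)\le2d\exp(-cL2^{J-j}),
$$
where $c>0$ depends only on $d$. Outside this event, the bias, the noise and the rounding error total at most $r_j/2$. The rounded value is then accepted, and $E_{j+1}$ occurs.

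On $E_j\setminus E_{j+1}$, the restrictions on the updates give $|\hat\beta_{n,L}-\beta|\le5r_j$. As $nr_j^2\le4L^84^{J-j}$, these events together contribute at most
$$
200\,d\,L^8\sum_{i\ge1}4^i\exp(-cL2^i),
$$
which tends to zero as $L\to\infty$.

On $E_J$, the final ball contains $\beta$, so projection does not increase the error. The bias of $y_J$ is at most $r_J/(2L^5)\le1/(Ln^{1/2})$, and its variance is at most $(a+2/L)/N_J$. Adding the contributions proves the lemma. ∎

Now choose $L_n\to\infty$ so slowly that, for all large $n$,
$$
n\ge n_{L_n},\qquad\delta_n:=\delta(L_n)\ge\alpha_n^{1/2}.
$$
Set $\hat\beta_n=\hat\beta_{n,L_n}$.

### 3.2. Proofs of the theorems

**Lower bounds.** Let $P\in\mathcal P^{\rm int}$ and $\theta=\theta(P)$. Let $b_1,\dots,b_k$ be linearly independent, with $p\pm b_i$ densities in $\mathcal P_\theta$. For $\sum|u_i|<1$, choose $\eta(u)$ so that $p_{\theta,\eta(u)}=p+\sum u_ib_i$. By (C1) and (C2),
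$$
\xi_{\theta+t,\eta(u)}-\xi_{\theta,\eta(u)}=t^T\dot\xi_P+o(|t|)\qquad\text{as }(t,u)\to0 .
$$
Since $|b_i|\le p$, the submodel $(t,u)\mapsto P_{\theta+t,\eta(u)}$ is differentiable in quadratic mean at zero, with score $(\dot\ell,b_1/p,\dots,b_k/p)$. Let $I_b$ be its efficient information for $\theta$.

Suppose $I_b$ is non-singular. The local asymptotic minimax theorem [31, Theorem 8.11] states that every estimator sequence satisfies
$$
\sup_F\ \liminf_n\ \max_{(t,u)\in F}nE_{(t,u)/\sqrt n}\,|\tilde\beta_n-\beta|^2\ge\operatorname{tr}AI_b^{-1}A^T,
$$
where $F$ ranges over finite sets. If $I_b$ is singular, some direction $(t,u)$ with $t\ne0$ has zero score. Every multiple of $(t,u)/\sqrt n$ is then asymptotically indistinguishable from zero, and the corresponding risk for $\theta$ is infinite.

The matrices $I_b$ decrease to $I^\circ(P)$ along a suitable increasing sequence of families. Taking $P$ arbitrarily close to $P_0$ in $\mathcal P_{\theta_0}$, and using Theorem 2.1, proves part (a) and the lower bound in part (b) of Theorem 3.2. Both hold with $\liminf_n$ in the definition of $R$. Since $\bar v\ge v$, the lower bound in Theorem 3.1 follows as well.

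**Upper bounds.** For Theorem 3.1, we may suppose that the right side is finite. Apply Lemma 3.1 with any interior point $\vartheta$ within $L_nn^{-1/2}$ of $\theta$, and with $a=\sup_{\mathcal P^{\rm int}}v$. For Theorem 3.2(b), apply it with $\vartheta=\theta_0$ and $a=\sup_{U(P_0,2\delta)}v$, where $\delta$ is the radius in the definition of $R$. Then let $\delta\downarrow0$.

**Proof of Theorem 3.2(c).** Use $\vartheta=\theta_0$ in the proof of Lemma 3.1, which gives $\Pr(E_J)\to1$. Condition on the split and on all blocks but the last, and consider an arbitrary sequence of realizations in $E_J$. Put $h_n=g_J-\beta_0$ and $v=v(P_0)$.

The set $\mathcal W_J$ contains every $P$ with $\|P-\bar P\|\le\delta_n/8$ and $|\theta(P)-\theta_n|\le r_J$. Since $\alpha_n=o(\delta_n)$ and $n^{1/2}r_J\to\infty$, it eventually contains any sequence within $O(n^{-1/2})$ of $P_0$ in both respects. For sequences $P\in\mathcal W_J$ with $\theta(P)=\theta_0+O(n^{-1/2})$, (3.2) and (3.3) give
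$$
Ph_n=A\{\theta(P)-\theta_0\}+o(n^{-1/2}),\qquad P|h_n|^2\le v+o(1).\tag{3.4}
$$

Let $P_t$ be either a nuisance path through $P_0$ or the path $P_{\theta_0+tc,\eta_0}$, and let $w$ be its score. Apply (3.4) at $t=0$ and $t=n^{-1/2}$, and then Lemma A.2. We find that $P_0h_nw$ converges to $0$ in the first case and to $Ac$ in the second. In both cases the limit is $P_0\psi w$.

The components of $\psi$ lie in the closed span of these scores, and $h_n$ is bounded in $L_2(P_0)$. Therefore $P_0h_n^T\psi\to P_0|\psi|^2=v$. With (3.4), this yields
$$
P_0|h_n-\psi|^2\to0 .\tag{3.5}
$$
Under $P_0$, the stated expansion of $y_J$ follows from (3.4), (3.5), Chebyshev's inequality and $N_J/n\to1$. The final projection is inactive with probability tending to one.

For the triangular array, $\bar P_J\to P_0$. By (3.5), $h_n\bar p_J^{1/2}$ converges to $\psi p_0^{1/2}$ almost everywhere on $\{p_0>0\}$, along a subsequence of any subsequence. By (3.4), its squared norm is at most $v+o(1)$. It therefore converges to $\psi p_0^{1/2}$ in $L_2(\mu)$. Consequently,
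$$
\bar P_Jh_nh_n^T\to P_0\psi\psi^T,\qquad\bar P_J|h_n|^21\{|h_n|>\epsilon n^{1/2}\}\to0\quad\text{for every }\epsilon>0 .
$$
Each mixture $(1-\delta_n/16)\bar P+(\delta_n/16)P_{ni}$ belongs to $\mathcal W_J$. The bias constraint thus gives
$$
\max_i|P_{ni}h_n-\bar Ph_n|\le\frac{32}{\delta_nL_nn^{1/2}}\to0 .
$$
The individual means are negligible, and the Lindeberg–Feller theorem completes the proof. ∎

### 3.3. Example: Incidental parameters (continued)

**Corollary 3.1 (The Neyman–Scott problem).** *Let $k$ be a probability kernel as in case 1 of Lemma 2.3, and suppose that $(\theta,G)$ is identifiable in the mixture model. For independent observations with densities $k(\cdot|z_i;\theta)$,*
$$
\lim_{n\to\infty}\ n\,\inf_{\tilde\theta_n}\ \sup_{\theta,z_1,\dots,z_n}E|\tilde\theta_n-\theta|^2=\sup_{\theta\in\operatorname{int}\Theta,\ G}\operatorname{tr}I^*(P_{\theta,G})^{-1}.
$$

**Proof.** Each law $k(\cdot|z_i;\theta)$ belongs to $\mathcal P_\theta$, so Theorem 3.1 gives the upper bound. The maximal risk is at least its average when the $z_i$ are drawn independently from $G$. This gives the lower bound. ∎

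Thus arbitrary incidental parameters cost no more, asymptotically, than independent draws from an unknown distribution. Theorem 3.2(c) gives the limit law when their empirical distribution converges.

## 4. Multisample models

Consider (1.2) with independent samples $X_{s1},\dots,X_{sn_s}$, where $n=\sum n_s$ and $n_s/n\to w_s>0$. Suppose that:

* $\beta$ ranges over a compact convex set with non-empty interior, and $H$ is a compact convex metric space;
* each $k_s$ is affine in $\eta$, $k_s^{1/2}$ satisfies (C1), and $W_s>0$;
* the densities $p_1,\dots,p_S$ determine $(\beta,\eta)$.

The normalizing constants destroy convexity. The device of Scott and Wild, which treats them as free parameters, restores it. Define the *reparametrized model*
$$
p^*(s,x;\beta,\rho,\eta)=\frac{\rho_sk_s(x;\beta,\eta)}{\sum_t\rho_tW_t(\beta,\eta)},\qquad\rho_1=1,\quad\theta=(\beta,\rho_2,\dots,\rho_S).\tag{4.1}
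$$
Let $(\rho_2,\dots,\rho_S)$ range over a compact box in $(0,\infty)^{S-1}$ whose interior contains all the values $\rho_s=w_sW_1/(w_1W_s)$. At these values, (4.1) equals $w_sp_s(x;\beta,\eta)$; call this law $P^*_{\beta,\eta}$.

The model (4.1) satisfies (C1)–(C3). Convexity holds because, for fixed $\theta$, it consists of the normalized members of a convex set of finite measures. The symbols $I^*$, $v$ and $V$ now refer to this model.

Let $\ell^*_\beta$ and $I^*_\beta$ be the multisample efficient score and information for $\beta$, with the inner product $\sum_sw_sE_s$ as in [13]. The nuisance paths are those along which each $p_s$ is differentiable in quadratic mean and the ratios $W_s/W_1$ are differentiable.

**Theorem 4.1 (Efficiency in a multisample model).** *There is an estimator $\hat\beta_n$ with the following properties.*

*(a) If $V$ is bounded over the members of (4.1) with $\theta$ interior, then $\hat\beta_n$ is asymptotically minimax, and*
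$$
\lim_{n\to\infty}\ n\,\inf_{\tilde\beta_n}\ \sup_{\beta,\eta}E|\tilde\beta_n-\beta|^2=\sup_{\beta\ {\rm interior},\ \eta}\operatorname{tr}I_\beta^{*-1}.
$$

*(b) If $\beta_0$ is interior, and $\bar V<\infty$ and $\bar v=v$ at $P^*_{\beta_0,\eta_0}$, then*
$$
n^{1/2}(\hat\beta_n-\beta_0)=n^{-1/2}\sum_{s=1}^S\sum_{i=1}^{n_s}I_\beta^{*-1}\ell^*_\beta(s,X_{si})+o_P(1).\tag{4.2}
$$

**Proof.** We first compare the bounds. Consider a member of (4.1) with non-singular $I^*$, under which the label $s$ has probabilities $w'_s$. The scores for $\rho$ span the centered functions of $s$. The other scores differ from the multisample scores by functions of $s$, and multisample scores are orthogonal to all such functions. Block inversion gives
$$
AI^{*-1}A^T=I^*_\beta(w')^{-1},\qquad AI^{*-1}\ell^*=I^*_\beta(w')^{-1}\ell^*_\beta(w'),\tag{4.3}
$$
where the argument $w'$ indicates the weights. The form $c^TI^*_\beta(w')c$ is an infimum of weighted sums of squares over a set that does not depend on the weights. Hence
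$$
I^*_\beta(w')\ge\min_s(w_s'/w_s)\,I_\beta^*(w).\tag{4.4}
$$

Next we pass to randomly chosen labels, as in the design of [9]. Choose $N\le n$ with $N/n\to1$ and $n_s-Nw_s\ge n^{2/3}$ for all $s$. Draw $N$ independent labels with probabilities $w_s$, and pair each with the next unused observation from the corresponding sample. Except on an event of probability $o(1/n)$, on which a sample is exhausted, this reproduces an i.i.d. sample from $P^*_{\beta,\eta}$. Apply the estimator of Section 3.1 to it, and return a fixed value on the exceptional event.

Within distance $2/L$ of $P^*_{\beta,\eta}$, the label probabilities are $w_s+O(1/L)$. Lemma 3.1, (4.3) and (4.4) therefore give the upper bound in (a). Theorem 3.2(c) and (4.3) give (b), since $\ell^*_\beta$ is centered in each sample and only $o(n)$ observations are unused.

For the lower bound, fix $\gamma>0$. Take an i.i.d. sample of size $\lceil(1+\gamma)n\rceil$ from any member of (4.1) sufficiently close to $P^*_{\beta,\eta}$. With probability $1-o(1/n)$, uniformly, it contains at least $n_s$ observations with label $s$, for every $s$. Any multisample estimator, which we may take to be bounded, thus yields an estimator in (4.1) with the same risk up to $o(1/n)$. Apply the lower bound of Section 3.2 and let $\gamma\downarrow0$. ∎

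The next result needs neither a compact nuisance set nor a semicontinuity assumption.

**Corollary 4.1 (Efficiency for an arbitrary kernel).** *Let*
$$
k_s(x;\beta,g)=\int k_s(x|z;\beta)g(z)\,d\nu(z),
$$
*with kernels as in case 2 of Lemma 2.3 and $W_s>0$. Let $g$ range over all $\nu$-densities bounded away from zero and infinity, and suppose that $(\beta,g)$ is identifiable. Then one estimator satisfies (4.2) at every $(\beta_0,g_0)$ for which $\beta_0$ is interior and $I^*$ is non-singular. Here the multisample nuisance tangent space is the usual one, namely the closure of*
$$
\{E_s[h(Z)|X]-E_sh(Z):h\text{ bounded}\}.
$$

**Proof.** For $c=2,3,\dots$, let $\mathcal P^c$ be the model (4.1) with $H=H_c$, using increasing boxes for $\rho$. Let $c_0$ be the first index for which $\mathcal P^c$ contains the true law. By identifiability, $g_0\in H_{c_0}$.

Put $d(P,Q)=\sum_j2^{-j}|P(F_j)-Q(F_j)|$, where $(F_j)$ is a countable generating algebra. Let $\hat c$ be the first $c$ for which $\mathcal P^c$ is within $d$-distance $N^{-1/4}$ of the empirical law of the i.i.d. sample constructed above. Each $\mathcal P^c$ is compact, and the empirical law converges in $d$ at rate $N^{-1/2}$. Hence $\Pr(\hat c=c_0)\to1$. Use the estimator for $\mathcal P^{\hat c}$.

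On $H_{c_0}$ we have $g\le c_0^2g_0$, so case 1 of Corollary 2.1 applies. The differences $g-g_0$ span all bounded functions with $\nu$-integral zero. The tangent space is therefore the stated one, whatever the value of $c_0$. Theorem 4.1(b) completes the proof. ∎

For $S=1$, the corollary says that in every identifiable mixture model of this kind, the information bound is attained wherever it is finite.

### 4.1. Example: Case-control study with a mismeasured exposure (continued)

Suppose that the characteristic function of the error satisfies
$$
|\varphi(t)|\ge c\exp(-Ct^2)\qquad\text{for some }c,C>0 .
$$
Normal, Laplace, logistic, Student and stable errors all qualify. We verify the conditions of Corollary 4.1, with $\nu$ equal to Lebesgue measure on $[0,1]$.

The kernel $e(x-z)\exp(s\beta z)$ satisfies case 2 of Lemma 2.3. Since $\varphi$ has no zeros, the two observed laws determine $g$ and $\exp(\beta z)g(z)/W_1$. They therefore determine $\beta$.

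It remains to show that $I^*$ is non-singular. In (4.1), give the controls coefficient $1$ and the cases coefficient $\rho$, with true value $\rho^0$. Let $h(z)=\exp\{-z^2/(2\tau^2)\}$ with $\tau^2>2C$. For $j=0,1$, the Fourier transforms of $z^jh(z)$ and $z^j\exp(\beta_0z)h(z)$ remain integrable after division by $\varphi$. Fourier inversion gives bounded functions $a_j$ and $b_j$ with
$$
Ea_j(z+\varepsilon)=z^jh(z),\qquad Eb_j(z+\varepsilon)=z^j\exp(\beta_0z)h(z).
$$
Put $f_j(1,x)=a_j(x)$ and $f_j(0,x)=-\rho^0b_j(x)$. Under (4.1), the mean of $f_j$ is
$$
\frac1{1+\rho W_1}\int_0^1\{\rho\exp(\beta z)-\rho^0\exp(\beta_0z)\}z^jh(z)g(z)\,dz .
$$
This vanishes at $(\beta_0,\rho^0)$ for every $g$. Its derivative with respect to $(\log\rho,\beta)$ is a positive multiple of the Gram matrix of $(1,z)$ under the weight $\exp(\beta_0z)h(z)g_0(z)$. That matrix is non-singular, so Theorem 2.1 shows that $I^*$ is non-singular.

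Consequently, $\beta$ can be estimated efficiently at every interior $\beta_0$ and every exposure density bounded away from zero and infinity. The efficient score was never computed, and neither the exposure density nor the error needs any further regularity or moment condition.

## 5. Discussion

Theorem 3.1 establishes Stein's principle, with the exact constant, for models satisfying (C1)–(C3). Theorems 2.1 and 3.2 identify the local minimax risk both as the upper limit of the information bound and as the best variance available from estimating functions. In multisample models, the Scott–Wild reparametrization has a role even when it does not reduce the likelihood to finitely many parameters: it makes the model convex in the nuisance parameter.

The results have limits. The estimator is defined through infinite-dimensional convex problems with very conservative constants, and it is not proposed as a practical algorithm. Nothing is asserted about maximum likelihood. Condition (C2) excludes many models with a non-identified mixing distribution, such as short binary panels. Theorem 4.1 requires information about the normalizing constants as well as about $\beta$. Finally, where $\bar v>v$, Theorem 3.2 rules out locally uniform attainment of $v$, but it does not decide whether $v$ can be attained pointwise.

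## Appendix A

### A.1. Continuity of the score

**Lemma A.1.** *Under (C1) and (C2),*
$$
\omega(M):=\sup_{P\in\mathcal P}P|\dot\ell_P|^21\{|\dot\ell_P|>M\}\to0\qquad\text{as }M\to\infty,
$$
*and $\|\dot p_1-\dot p_2\|_{p_1+p_2}\to0$ uniformly as $\|P_1-P_2\|\to0$.*

**Proof.** Let $M_n\to\infty$ and $P_n\in\mathcal P$. Along a subsequence, $\xi_n\to\xi$ and $\dot\xi_n\to\dot\xi$ in $L_2(\mu)$ and almost everywhere. The indicator of $\{|\dot\ell_n|>M_n\}$ tends to zero almost everywhere on $\{\xi>0\}$, and $\dot\xi=0$ elsewhere. Hence $\int|\dot\xi_n|^21\{|\dot\ell_n|>M_n\}\,d\mu\to0$. This proves the first claim.

For the second, write $\dot p_1-\dot p_2=2\xi_1(\dot\xi_1-\dot\xi_2)+\dot\ell_2\xi_2(\xi_1-\xi_2)$. Splitting at $|\dot\ell_2|=M$ gives
$$
\|\dot p_1-\dot p_2\|_{p_1+p_2}\le2\|\dot\xi_1-\dot\xi_2\|_2+\{M^2\|\xi_1-\xi_2\|_2^2+\omega(M)\}^{1/2}.
$$
Use uniform continuity, and then let $M\to\infty$. ∎

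### A.2. Differentiation of expectations

The following is a standard lemma, in a form that allows the function to vary.

**Lemma A.2.** *Let $P_t$ be differentiable in quadratic mean at $P$ with score $w$. If $t_n\downarrow0$ and $P|h_n|^2+P_{t_n}|h_n|^2$ is bounded, then*
$$
t_n^{-1}(P_{t_n}h_n-Ph_n)-Ph_nw\to0 .
$$

**Proof.** Factor $p_{t_n}-p=(\xi_{t_n}+\xi)(\xi_{t_n}-\xi)$. Differentiability and the Cauchy–Schwarz inequality show that the displayed expression equals
$$
\tfrac12\int h_n(\xi_{t_n}-\xi)w\xi\,d\mu+o(1).
$$
On $\{|w|\le M\}$, the integral is at most $M\|h_n\xi\|_2\|\xi_{t_n}-\xi\|_2\to0$. On the complement, it is bounded by a constant times $(Pw^21\{|w|>M\})^{1/2}$. Let $M\to\infty$. ∎

## Appendix B

### B.1. Proof of Lemma 2.2

We may assume $a\le K$. Take $f$ from Lemma 2.1, with $\epsilon/3$ in place of $\epsilon$. Put
$$
\vartheta=\theta(Q),\qquad\lambda=\frac{3(K+1)}{\epsilon r},\qquad h=f1\{|f|\le\lambda\},\qquad g=A\vartheta+h .
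$$
All order symbols below refer to $r\to0$, and are uniform in $Q$, $f$ and $P$.

Let $P=P_{\theta,\eta}$ be as in the lemma, and put $t=\theta-\vartheta$ and $P'=P_{\vartheta,\eta}$. If $r_*<\delta/(2C_0)$, then $P'\in U(Q,\delta)$ by (2.1). Thus $P'f=0$ and $P'|f|^2\le K+1$. By (C1),
$$
\Delta:=\xi-\xi'=t^T\dot\xi'+\Delta_1,\qquad\|\Delta_1\|_2=o(r).
$$
For every $M$,
$$
\|h\Delta\|_2^2\le2\lambda^2\|\Delta_1\|_2^2+\tfrac12r^2M^2(K+1)+\tfrac12\lambda^2r^2\omega(M).
$$
Since $\lambda r$ is constant, Lemma A.1 gives $\|h\Delta\|_2=o(1)$. Hence
$$
(P|h|^2)^{1/2}\le(a+\epsilon/3)^{1/2}+o(1),
$$
which proves the variance bound for small $r$.

For the bias, write
$$
Ph=P'h+2\int h\xi'\Delta\,d\mu+\int h\Delta^2\,d\mu .
$$
The first term has norm $|P'(f-h)|\le(K+1)/\lambda=\epsilon r/3$. The third has norm at most $\|h\Delta\|_2\|\Delta\|_2=o(r)$. The second equals $(P'h\dot\ell_{P'}^T)t+o(r)$. Moreover, for every $M$,
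$$
|P'(f-h)\dot\ell_{P'}^T|^2\le(K+1)\{M^2(K+1)/\lambda^2+\omega(M)\},
$$
so the left side is $o(1)$. Lemma 2.1 now gives $|Ph-At|\le2\epsilon r/3+o(r)$. Choose $r_*$ small enough. ∎

### B.2. Proof of Lemma 2.3

Let $\dot\ell_0$ be the score of the kernel. Let $p$, $\dot p$ and $j$ be obtained by mixing $k$, $\dot\ell_0k$ and $|\dot\ell_0|^2k$, respectively. In case 3, they are the images of the corresponding full-data functions under the known positive contraction of $L_1$. In all cases, $|\dot p|^2\le pj$, and $j=0$ almost everywhere on $\{p=0\}$.

The three maps $p$, $\dot p$ and $j$ are jointly continuous into $L_1(\mu)$:

* In case 1, they are integrals of continuous $L_1(\mu)$-valued functions on a compact space.
* In case 2, the integrands are continuous in $\theta$ in $L_1(\mu\times\nu)$. For fixed integrable $F$, the map $g\mapsto\int F(\cdot,z)g(z)\,d\nu(z)$ is continuous on $H_c$ by dominated convergence.
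* In case 3, the full-data functions are themselves jointly continuous in $L_1$.

Define $\dot\xi=\dot p/(2p^{1/2})$, with $\dot\xi=0$ where $p=0$. Along a convergent sequence of parameters, pass to a subsequence on which $p$, $\dot p$ and $j$ converge almost everywhere. Then $\dot\xi$ converges almost everywhere, and $4|\dot\xi|^2\le j$. The generalized dominated convergence theorem gives convergence in $L_2(\mu)$. So $\dot\xi$ is jointly continuous, as is $\xi$.

Finally, $\theta\mapsto p$ is continuously differentiable in $L_1(\mu)$ with derivative $\dot p$. Along a segment, it has a version that is absolutely continuous for almost every $x$. Apply the chain rule to $(p+\epsilon)^{1/2}$ and let $\epsilon\downarrow0$, using $|\dot p|/p^{1/2}\le j^{1/2}$. This gives
$$
\xi_{\theta+t,\eta}-\xi_{\theta,\eta}=\int_0^1t^T\dot\xi_{\theta+ut,\eta}\,du,
$$
and differentiability follows from the continuity of $\dot\xi$. ∎
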